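\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\SAut}{\operatorname{SAut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\kk}{\mathfrak k}
\newcommand{\SA}{\mathsf A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Superrigidity in Small Dimension for the\\ Automorphism Group of a Free Group}
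\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Grunewald and Lubotzky obtained many arithmetic quotients of finite index subgroups of $\Aut(F_n)$ from the relation modules of finite groups. We prove a converse. If $n$ is large and $\Gamma\le\Aut(F_n)$ is any subgroup of finite index, then every non-trivial composition factor of an integral representation of $\Gamma$ of dimension at most $n^2/1000$ is, virtually, one of their representations or the dual of one. In dimension up to $2^{n^{1/5}}$ we show that an integral representation with infinite image takes non-trivial unipotent values. No congruence hypothesis is made on $\Gamma$.
\end{abstract}

\tableofcontents

\section{Introduction}

Write $F=F_n$ for a free group of rank $n$. Up to duals, tensor operations and induction, the known irreducible representations of the finite index subgroups of $\Aut(F_n)$, for large $n$, are of three kinds:
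\begin{itemize}
\item the action on $F_n/F_n'\cong\Z^n$,
\item the actions, found by Grunewald and Lubotzky \cite{GL}, on the pieces of the relation modules of finite quotients of $F_n$,
\item those of finite image.
\end{itemize}
Is this list complete? This is the analogue for $\Aut(F_n)$ of the superrigidity of $\SL(n,\Z)$ \cite{BMS}.

For the whole group there are answers in small dimension. Potapchik and Rapinchuk \cite{PR} classified the representations of $\Aut(F_n)$ of dimension at most $2n-2$. Kielak \cite{Ki} showed for $n\ge6$ that the complex representations of $\operatorname{Out}(F_n)$ of dimension less than $\binom{n+1}{2}$ factor through $\GL(n,\Z)$. Both arguments use finite subgroups, and the representations of \cite{GL} appear only after passing to a subgroup $\Gamma$ of finite index, which may be torsion-free. Since the congruence subgroup problem is open, there is no description of such subgroups. What the literature offers for arbitrary $\Gamma$, to our knowledge, is property (T) \cite{KNO,KKN} and the restrictions on certain free subgroups which go back to Formanek and Procesi \cite{FP} (see \cite{AG} for recent progress).

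We show here that the list is complete for integral representations whose dimension is at most a small constant times $n^2$. Throughout, $n_0$ denotes a sufficiently large absolute constant. One consequence of the main result (Theorem \ref{main}) is:

\begin{theorem}\label{slm}
Let $n\ge n_0$ and $2\le m\le n^2/1000$. Some subgroup of finite index in $\Aut(F_n)$ maps onto a subgroup of finite index in $\SL(m,\Z)$ if and only if $m=n$ or $m$ is a multiple of $n-1$.
\end{theorem}

The ``if'' part is due to Grunewald and Lubotzky. The ``only if'' part needs just Zariski density, and it has a version for all simple groups.

\begin{corollary}\label{types}
Let $n\ge n_0$ and $d\le n^2/1000$. Let $\mathcal H\le\GL(d)$ be an absolutely almost simple group over a number field with ring of integers $\mathcal O$. If a subgroup of finite index in $\Aut(F_n)$ has a homomorphism to $\mathcal H(\mathcal O)$ with Zariski dense image, then $\mathcal H$ is of type $A_{m-1}$, where $m=n$ or $m$ is a multiple of $n-1$.
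\end{corollary}

To state the main result we recall the construction of \cite{GL}, in cohomological form. Let $\pi:F\to G$ be an epimorphism onto a finite group, with kernel $K$. Let $\Gamma(G,\pi)\le\Aut(F)$ be the stabiliser of $\pi$. For each irreducible $\C[G]$-module $V$, the group $\Gamma(G,\pi)$ acts on $H^1(F,V)$, and
\begin{equation}\label{decomp}
H^1(K,\C)=\bigoplus_V H^1(F,V)\otimes V^* .
\end{equation}
So the duals $H^1(F,V)^*$ are the pieces of the relation module $\C\otimes K/K'$. The dimension of $H^1(F,V)$ is $n$ if $V$ is trivial, and $(n-1)\dim V$ otherwise.

Call a complex representation {\it integral} if all eigenvalues of all elements of its image are algebraic integers. This holds for homomorphisms to $\GL(d,\mathcal O)$. It is inherited by subquotients, duals, tensor products and Galois conjugates.

\begin{theorem}\label{main}
Let $n\ge n_0$, let $\Gamma\le\Aut(F_n)$ be of finite index, and let $\rho$ be an integral representation of $\Gamma$ of dimension at most $n^2/1000$. Then there is a subgroup $\Gamma_0\le\Gamma$ of finite index such that every composition factor of $\rho|_{\Gamma_0}$ is trivial, or isomorphic to $H^1(F,V)$ or to $H^1(F,V)^*$ for an irreducible representation $V$ of $F$ with finite image.
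\end{theorem}

The first half of the proof works in a much larger range. If $F=\langle b\rangle*A$ with $b\ne1$, and $w\in A$, the automorphism which fixes $A$ pointwise and sends $b$ to $bw$ is called a {\it transvection}.

\begin{theorem}\label{transv}
Let $n\ge n_0$, let $\Gamma\le\Aut(F_n)$ be of finite index, and let $\rho$ be an integral representation of $\Gamma$ of dimension at most $2^{n^{1/5}}$. If $\rho(\Gamma)$ is infinite, then $\Gamma$ contains a transvection $b\mapsto bw$, with $w$ in a free factor of rank two, whose image is a non-trivial unipotent matrix.
\end{theorem}

\begin{corollary}\label{cocompact}
Let $n\ge n_0$ and $d\le 2^{n^{1/5}}$. Let $\mathcal H\le\GL(d)$ be a semisimple $\Q$-group with $\mathcal H(\R)/\mathcal H(\Z)$ compact. Then every homomorphism from a subgroup of finite index in $\Aut(F_n)$ to $\mathcal H(\Z)$ has finite image.
\end{corollary}

{\it Example 1:} The exterior square of $H^1(F,\C)$ has dimension $\binom n2$, and for odd $n>3$ this is neither $n$ nor a multiple of $n-1$. So the range in Theorem \ref{main} is the best possible up to the constant.

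{\it Example 2:} Malestein and Putman \cite{MP} found pieces $H^1(F,V)$ on which the image is infinite, although the transvections along powers of primitive elements act with finite order. This is why we work with free factors of rank two rather than one.

\medskip
Here is the plan of the proof. For $\SL(n,\Z)$, the analogue of Theorem \ref{transv} comes from the fact that the $q$-th powers of the elementary matrices generate a subgroup of finite index. Nothing like this is available for $\Aut(F_n)$, and we use a fixed point argument instead. Section \ref{Trans} contains algebraic preliminaries on transvections. In Section \ref{Proj} we show that the projections onto the fixed sets of the automorphism groups of two overlapping free factors commute, up to an error which is exponentially small in the overlap. In Section \ref{Finite} we assume that the transvections have finite order. The automorphism groups of independent free factors then virtually commute, so all but very few of them have finite image. We construct random paths of bases which avoid the exceptions, and combine them with Section \ref{Proj} to find almost fixed points in the symmetric space. Section \ref{Quad} treats the remaining case: from the transvections we build a representation $V$ of $F$ and an equivariant map to $H^1(F,V)$. This reverses a construction which is known for braid groups under the names of Long and Moody \cite{Lo}. The proofs are put together in Section \ref{Proofs}, and Section \ref{Concl} says what remains open.

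\section{Transvections}\label{Trans}

In this section we fix notation and prove a commutator formula which carries information from one transvection to another. Here $\rho:\Gamma\to\GL(E)$ is any complex representation, of dimension $d$, of a finite index subgroup of $\Aut(F)$, and $n$ is large. We are always free to shrink $\Gamma$, so we take it normal in $\Aut(F)$. The induced representation of $\Aut(F)$ is called $\tilde\rho$.

\subsection{Free factors}

Given a splitting $F=P*D$, we let $\Aut(P)$ act trivially on $D$. We write $\h(P)$ for the Lie algebra of the Zariski closure of $\rho(\Gamma\cap\Aut(P))$; it may depend on $D$. When a basis of $F$ is fixed we call its elements {\it letters}. For a set $I$ of letters, $F_I$ is the factor it generates, and $\h(I)=\h(F_I)$, the complement being generated by the other letters.

The {\it Nielsen moves} are the automorphisms $x\mapsto xy^{\pm1}$ and $x\mapsto y^{\pm1}x$, for letters $x\neq y$. They generate the subgroup $\SAut(F)$ of index two. A move on $x,y$ is a commutator of a move on $x,z$ and a move on $z,y$, for any third letter $z$. We use two known results.
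\begin{itemize}
\item[{\bf K}:] (\cite{KNO,KKN}) The group $\Aut(F_k)$ has property (T) for $k\ge5$. There is an absolute constant $c$ such that, for $k\ge6$, any vector $v$ in a unitary representation of $\SAut(F_k)$ lies within $c\sqrt k\,\max_s\|sv-v\|$ of an invariant vector. Here $s$ runs over the Nielsen moves.
\item[{\bf G}:] (see \cite{Wa}) Let $F=P*D$ and let $Y$ be a basis of $D$. The pointwise stabiliser of $P$ in $\Aut(F)$ is generated by the automorphisms which invert an element of $Y$, or multiply it by another element of $Y$ or by an element of $P$. Hence any two bases of complements of $P$ are joined by a sequence of such moves.
\end{itemize}
By {\bf K}, the Lie algebra $\h(P)$ is perfect if $P$ has rank at least $5$.

\begin{lemma}\label{count}
A family of pairwise commuting non-zero perfect subalgebras of $\mathfrak{gl}(E)$ has fewer than $d$ members.
\end{lemma}
\begin{proof}
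Their Levi subalgebras commute and have trivial centre. So they span a direct sum inside $\mathfrak{sl}(E)$, which has rank $d-1$.
\end{proof}

\subsection{Unipotence}

A {\it cut} is a pair $\sigma=(b,A)$ with $F=\langle b\rangle*A$ and $b\ne1$. We write $\tau_\sigma(w)$ for the transvection $b\mapsto bw$. The map $\tau_\sigma:A\to\Aut(F)$ is a homomorphism, and
\begin{equation}\label{conj}
\varphi\,\tau_\sigma(w)\,\varphi^{-1}=\tau_\sigma(\varphi(w))\qquad(\varphi\in\Aut(A)).
\end{equation}
A letter $b$ of a basis determines a cut, also denoted by $b$, in which $A$ is generated by the other letters. For a free factor $B$, let $\Sigma(B)$ be the set of cuts $(b,A)$ with $B\le A$.

Recall that a finitely generated subgroup of $\GL(d,\C)$, all of whose eigenvalues are roots of unity, is virtually unipotent. Indeed, the orders of these roots are bounded, so an identity $(g^N-1)^d=0$ holds on the Zariski closure. The next lemma is of the type proved in \cite{FP} and \cite{AG}.

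\begin{lemma}\label{unip}
There is a characteristic subgroup $R\le F$ of finite index with the following property. If $B$ is a free factor of rank at most $n-3$, $\sigma\in\Sigma(B)$ and $w\in B\cap R$, then $\tau_\sigma(w)\in\Gamma$ and $\rho(\tau_\sigma(w))$ is unipotent.
\end{lemma}
\begin{proof}
Let $F=B*\langle x,y,z\rangle$ and $w\in B$. The automorphisms $\tau_x(w),\tau_y(w),\tau_z(w)$ commute, and the products of one, two or three distinct ones are all conjugate. For instance, the product of all three fixes $xz^{-1}$ and $yz^{-1}$ and sends $z$ to $zw$. Put their images under $\tilde\rho$ in triangular form, and apply any homomorphism $\C^*\to\R$ to the diagonal entries. We get real vectors $v_1,v_2,v_3$ whose seven non-empty sums have equal length. Since
$$|v_1+v_2+v_3|^2=\sum_{i<j}|v_i+v_j|^2-\sum_i|v_i|^2,$$
this length is zero. So all eigenvalues in $\tilde\rho(\tau_x(B))$ are roots of unity.

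Hence $B$ has a subgroup $B_1$ of finite index with $\tau_x(B_1)\le\Gamma$ and $\tilde\rho(\tau_x(B_1))$ unipotent. Choose $R$ inside the preimage of $B_1$ under a retraction $F\to B$. This suffices, as $\Aut(F)$ is transitive on the pairs $(B,\sigma)$ with $B$ of rank $n-3$.
\end{proof}

We fix $R$, and put $B_0=B\cap R$ and $N_\sigma(w)=\log\rho(\tau_\sigma(w))$ for $w\in B_0$. Let $\mathfrak l(B)$ be the complex Malcev Lie algebra of the largest nilpotent quotient of $B_0$ of class $d$. Then $N_\sigma$ extends to a Lie homomorphism $\mathfrak l(B)\to\mathfrak{gl}(E)$. Its image is called $\n_\sigma(B)$. Conjugation by $g\in F$ gives a map $\mathfrak l(B)\to\mathfrak l(gBg^{-1})$, written $\delta\mapsto g\delta$.

\subsection{A commutator formula}

Let $C=\langle x_1,x_2\rangle$ be a free factor of rank two. For $u\in C_0$ we use the Fox derivatives to define $\partial_iu=(\partial u/\partial x_i)\,x_i\in\Z[C]$.

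\begin{lemma}\label{fox}
The images of the elements $\partial_1u,\partial_2u$ $(u\in C_0)$ span $\Q[C/C_0]$. In particular there are $u_1,u_2\in C_0$ and an integer $q\ge1$ with $\partial_1u_1+\partial_2u_2=q$ in $\Z[C/C_0]$.
\end{lemma}
\begin{proof}
Each $\partial_i$ induces a $C$-equivariant homomorphism $C_0\to\Z[C/C_0]$, so the span is a left ideal. It is enough to show that a vector $v$ in the unitary module $\C[C/C_0]$ which is killed by this ideal is zero. The cocycle with $x_1\mapsto x_1v$, $x_2\mapsto0$ vanishes on $C_0$, hence is a coboundary. So $v=p-x_1^{-1}p$ with $x_2p=p$. In the same way $v=p'-x_2^{-1}p'$. The second expression gives $\langle v,p\rangle=0$. The first then gives $x_1p=p$, that is, $v=0$.
\end{proof}

\begin{lemma}\label{stein}
Let $B$, $C=\langle x_1,x_2\rangle$ and $\langle b\rangle$ be generated by disjoint sets of letters, with $B$ of rank at most $n-5$. Let $\delta\in\mathfrak l(B)$. For $u\in C_0$ write $U=\rho(\tau_b(u))$ and $\partial_iu=\sum_j\epsilon_jg_j$, with $\epsilon_j=\pm1$ and $g_j\in C$. Then
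\begin{equation}\label{st}
N_{x_i}(\delta)-UN_{x_i}(\delta)U^{-1}=\sum_j\epsilon_jN_b(g_j\delta).
\end{equation}
As $u$ and $i$ vary, these elements span the space $\mathfrak m_\delta$ spanned by all $N_b(g\delta)$, $g\in C$. In particular, if $\n_b(C)$ commutes with $N_{x_1}(\delta)$ and $N_{x_2}(\delta)$, then $N_b(\delta)=0$.
\end{lemma}
\begin{proof}
List the terms of $\partial_iu$ in the order of the occurrences of $x_i^{\pm1}$ in $u$. For $w\in B_0$, the automorphism $\tau_{x_i}(w)$ sends $u$ to $(\prod_jg_jw^{\epsilon_j}g_j^{-1})u$. By (\ref{conj}),
$$e^{N_{x_i}(w)}\,U\,e^{-N_{x_i}(w)}\,U^{-1}=\prod_je^{\epsilon_jN_b(g_jwg_j^{-1})}.$$
Both sides are polynomial in $w$, so the identity holds on the Malcev completion. Put $w=\exp(t\delta)$ and differentiate at $t=0$ to get (\ref{st}).

Through conjugation by the matrices $U$, the group $C_0$ acts unipotently on $\mathfrak m_\delta$. The elements (\ref{st}) span a submodule. By Lemma \ref{fox} this submodule maps onto the coinvariants of $\mathfrak m_\delta$, so it is all of $\mathfrak m_\delta$.
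\end{proof}

We say that $\rho$ {\it kills transvections} if $\n_\sigma(B)=0$ for all free factors $B$ of rank two and all $\sigma\in\Sigma(B)$. By Lemma \ref{stein}, the same then holds for all $B$ of rank at most $n-5$.

\begin{corollary}\label{lower}
If $d<n/6$, then $\rho$ kills transvections.
\end{corollary}
\begin{proof}
Suppose that $\n_b(B)\ne0$, where $B$ is generated by two letters other than $b$. Among the remaining letters choose $\lfloor(n-3)/5\rfloor$ disjoint blocks of five. In a block $I$ choose disjoint pairs, generating $C=\langle x_1,x_2\rangle$ and $C'$. Lemma \ref{stein} for the factors $B,C'$ shows that $\n_b(C')\ne0$. For the factors $C',C$ it then shows that $\n_{x_i}(C')\ne0$ for some $i$. So $\h(I)\ne0$ for every block, contrary to Lemma \ref{count}.
\end{proof}

\section{Projections which almost commute}\label{Proj}

This section does not involve $\rho$. For a set $I$ of letters put $\SA_I=\SAut(F_I)$. Let $m$ be large. Let $X_1,X_2,X_3$ be disjoint non-empty sets of letters with $|X_2|=m$, whose union $X$ has at most $8m$ elements. Put $Y=X_1\cup X_2$ and $Y'=X_2\cup X_3$.

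\begin{proposition}\label{angle}
Consider a finite dimensional unitary representation of $\SA_X$ with finite image, and let $p_I$ be the orthogonal projection onto the vectors fixed by $\SA_I$. Then $\|p_{Y'}p_Y-p_X\|\le2^{-m/3}$.
\end{proposition}
\begin{proof}
Let $v$ be a unit vector fixed by $\SA_Y$. We first show, for certain subgroups of $\SA_{Y'}$, that projecting $v$ onto their fixed vectors nearly preserves its invariance. Note that a sequence $1=a_0\ge a_1\ge\dots\ge0$ which satisfies
\begin{equation}\label{three}
3(a_{j+1}-a_{j+2})\le a_j-a_{j+2}
\end{equation}
has $a_j-a_{j+1}\le2^{-j}$.

{\it First family.} Let $y$ be a letter of $X_3$ or its inverse, and let $F_Y$ act through $\tau_y$. The function $\chi(w)=\langle\tau_y(w)v,v\rangle$ is invariant under $\SA_Y$, in particular under inner automorphisms. So $\chi=\sum_Wc_W\operatorname{tr}_W$, with $c_W\ge0$ and $W$ irreducible unitary representations of $F_Y$. For a free factor $B\le F_Y$, the projection of $v$ onto the $B$-fixed vectors has squared norm $\sum_Wc_W\dim W^B$. This number depends only on the rank $j$ of $B$; call it $a_j$.

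Let $B'=B*\langle s,t\rangle$ be a free factor of rank $j+2$. We claim that the fixed spaces of $B*\langle s\rangle$, $B*\langle t\rangle$ and $B*\langle st\rangle$ are independent in $W^B/W^{B'}$. (This is a relative form of Scott's inequality \cite{Sc}.) Indeed, let $\xi,\eta,\xi+\eta$ be fixed by $s,t,st$ respectively. Then $(t-1)\xi=(s^{-1}-1)\eta$. The right side is orthogonal to $\xi$, so $t\xi=\xi$, and then $s\eta=\eta$. The claim gives (\ref{three}). Hence the projection of $v$ for the group $\tau_y(F_{X_2})$ is within $2^{(1-m)/2}$ of its projection for $\tau_y(F_Y)$. The latter is fixed by $\SA_Y$, by (\ref{conj}).

{\it Second family.} The groups $T_z=\tau_z(F_{X_3})$, $z\in Y$, commute. For $Z\subseteq Y$ let $v_Z$ be the projection of $v$ for the group $\prod_{z\in Z}T_z$. Its squared norm depends only on $j=|Z|$; now call this $a_j$. For distinct $z,z'\in Y\setminus Z$, the diagonal subgroup of $T_z\times T_{z'}$ is conjugate to $T_{z'}$ by a Nielsen move on $z,z'$, and this move fixes $v_Z$. The product of any two of the projections for $T_z$, $T_{z'}$ and the diagonal is the projection for $T_z\times T_{z'}$. So (\ref{three}) holds again, and $\|v_Z-v_Y\|^2\le2^{1-|Z|}$. A Nielsen move on $z,z'\in Y$ fixes $v_{X_2\setminus\{z,z'\}}$, so it moves $v_{X_2}$ by $O(2^{-m/2})$. By {\bf K}, the vector $v_{X_2}$ is within $O(\sqrt m\,2^{-m/2})$ of a vector fixed by $\SA_Y$. The same argument applies with $z^{-1}$ in place of $z$.

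We now have $O(m)$ subgroups of $\SA_{Y'}$, whose projections $p$ satisfy $\|(1-p_Y)pp_Y\|=O(\sqrt m\,2^{-m/2})$. Together they contain all Nielsen moves between $X_2$ and $X_3$. So every Nielsen move of $\SA_{Y'}$ is a product of at most four of their elements. Let $T$ be the average of the projections. By {\bf K}, $\|T-p_{Y'}\|\le1-c'm^{-2}$ with $c'>0$ absolute. Comparing $p_{Y'}$ with $T^{m^4}$, we find $\|(1-p_Y)p_{Y'}p_Y\|=O(m^5 2^{-m/2})$. Thus $p_{Y'}v$ is moved by $O(m^52^{-m/2})$ by the Nielsen moves of $\SA_Y$ and of $\SA_{Y'}$, hence by those of $\SA_X$. One more application of {\bf K} finishes the proof.
\end{proof}

We transfer this to Hadamard manifolds through the tangent space at a fixed point, as in Wang \cite{Wg}.

\begin{corollary}\label{hadamard}
Let $\SA_X$ act isometrically, through a finite group, on a Hadamard manifold. Let $x$ be a point, and $z$ the nearest point to $x$ which is fixed by $\SA_X$.

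{\rm (i)} We have $\dist(x,z)\le c\sqrt{|X|}\,\max_s\dist(x,sx)$, where $s$ runs over the Nielsen moves.

{\rm (ii)} If $x$ is fixed by $\SA_Y$, and $y$ is the nearest point to $x$ which is fixed by $\SA_{Y'}$, then $\dist(y,z)\le2^{1-m/3}\dist(x,z)$.
\end{corollary}
\begin{proof}
The map $\log_z$ is equivariant and $1$-Lipschitz, and $\xi=\log_zx$ is orthogonal to the invariant vectors. So (i) follows from {\bf K}. For (ii) put $\eta=\log_zy$. Then $|\xi|\ge\dist(x,y)\ge|\xi-\eta|$. Hence $|\eta|^2\le2\langle\xi,\eta\rangle\le2^{1-m/3}|\xi||\eta|$.
\end{proof}

Part (i) holds, with the same proof, for any set $X$ of at least six letters.

\section{Representations which kill transvections}\label{Finite}

The aim of this section is the following result, in which $\rho$ need not be integral.

\begin{theorem}\label{fixed}
Let $n\ge n_0$ and $d\le2^{n^{1/5}}$. If $\rho$ kills transvections, then all eigenvalues of all elements of $\rho(\Gamma)$ have absolute value one.
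\end{theorem}

We keep these hypotheses until the end of the proof, and put
$$m=\lceil(\log n)^2\rceil,\qquad r=8m+1,\qquad L=\lceil2n^{1/5}\rceil .$$

\subsection{Active factors}

Two free factors $B,B'$ are {\it independent} if they generate a free factor $B*B'$.

\begin{lemma}\label{active}
If $B$ has rank at most $n-5$, then $\h(B)$ does not depend on the complement of $B$. Call $B$ {\rm active} if $\h(B)\ne0$. A family of pairwise independent active factors of rank $r$ has fewer than $d$ members.
\end{lemma}
\begin{proof}
Fix a complement $D$ with a basis. Every $\Aut(F)$-conjugate of $\rho$ kills transvections, so $\tilde\rho(\tau_z(B))$ is finite for each letter or inverse letter $z$ of $D$. By (\ref{conj}), there is a subgroup $\Delta\le\Gamma\cap\Aut(B)$ of finite index such that $\tilde\rho(\Delta)$ centralises these finite groups. It also centralises $\tilde\rho(\Aut(D))$. By {\bf G}, we get $\rho(\psi\varphi\psi^{-1})=\rho(\varphi)$ for all $\varphi\in\Delta$ and all $\psi$ fixing $B$ pointwise. Such $\psi$ act transitively on the complements, which proves the first assertion. It follows that $\h(B)$ and $\h(B')$ commute for independent $B,B'$, and Lemma \ref{count} applies.
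\end{proof}

Let $\mathcal B$ be the set of ordered bases $\omega=(\omega_1,\dots,\omega_n)$ of $F$. The group $\Gamma$ acts freely on it from the left, with finitely many orbits. The Nielsen moves, applied to the entries, generate a commuting right action of $\SAut(F_n)$. In this section $\SA_J$, for a set $J$ of positions, refers to this right action. A basis is {\it good} if no $r$ of its entries generate an active factor. This property is $\Gamma$-invariant.

\subsection{Paths of good bases}

Split the positions into four sets $Z_1,\dots,Z_4$, each of size at least $n/5$. To {\it tag $Z_i$ from $Z_j$} means to multiply every entry in $Z_i$, on the left, by $L$ entries whose positions are chosen uniformly in $Z_j$. All choices are independent. Let $g_{12}$ be the random product of Nielsen moves which tags $Z_2$ from $Z_1$ and then $Z_1$ from $Z_2$. Let $g_{34}$ tag $Z_4$ from $Z_3$ and then $Z_3$ from $Z_4$. Put $g=g_{12}g_{34}$.

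\begin{proposition}\label{paths}
Let $s$ be a Nielsen move or the identity, and let $g,g'$ be independent copies of the random element above. Using further random choices, one can write $g^{-1}sg'$ as a product of at most $n^2$ Nielsen moves so that the following holds for every $\omega\in\mathcal B$. With probability at least $1-n^{-3}$, all bases on the resulting path from $\omega g$ to $\omega sg'$ are good.
\end{proposition}
\begin{proof}
{\it The path.} By symmetry we may assume that $s$ changes no entry in $Z_1\cup Z_2$. Starting from $\omega g$, we carry out three stages.
\begin{itemize}
\item[(a)] Replace each entry $x$ in $Z_3\cup Z_4$ by $\alpha x\beta$, where $\alpha$ and $\beta$ are products of $L$ entries with new random positions in $Z_2$. Call $x$ the {\it core} of the entry.
\item[(b)] Apply to the cores the moves making up $g_{34}^{-1}$, then $s$, then $g'_{34}$.
\item[(c)] Remove the factors $\alpha$ and $\beta$.
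\end{itemize}
In (b), a move $x\mapsto xw$ on a core is carried out by multiplying the entry on the right by $\beta^{-1}w\beta$, one Nielsen move at a time. Here $w^{\pm1}$ is either another core or an entry of $\omega$ in $Z_1\cup Z_2$. In both cases it is a word of length at most $(L+1)^2$ in the other current entries. A move $x\mapsto wx$ is carried out in the same way on the left, with $\alpha w\alpha^{-1}$.

We arrive at $\omega sg_{12}g'_{34}$. Now repeat the procedure with the two halves exchanged, with $\omega s$ in place of $\omega$, and with the identity in place of $s$. This replaces $g_{12}$ by $g'_{12}$. The total number of moves is $O(nL^3)$, which is less than $n^2$.

{\it The shape of the entries.} Fix a moment in the first half of the path; the second half is symmetric. Write the entries as words, not necessarily reduced, in the letters of $\omega$ during (a) and (b), and in the letters of $\omega s$ during (c). Their lengths are at most $\ell=10L^4$. The entries can be put in an order, depending only on the moment, such that each has a subword $t_1\cdots t_L$, its {\it guard}, with these properties:
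\begin{itemize}
\item $t_i$ is selected by a position $z_i$, and $z_1,\dots,z_L$ are independent and uniform in one set $Z_a$;
\item $t_i$ contains the letter $z_i$ once, and no other letter from $Z_a$;
\item the rest of this entry, and all earlier entries, do not depend on $z_1,\dots,z_L$.
\end{itemize}
During (a) and (c), take the order $Z_2,Z_1,Z_4,Z_3$ and use the tags as guards. During (b), do the same for $Z_2$ and $Z_1$, use $\alpha$ for the other entries, and put last the entry which is being changed. If that entry is being multiplied on the left, use $\beta$ as its guard.

{\it Independence.} Fix also a set of $r$ positions, and let $B$ be the random factor generated by the entries there. Take two independent samples $B,B'$, and list their $2r$ generators in the order above, first those of $B$. Suppose that each of these words contains exactly one occurrence of some letter which is absent from the earlier words. Then the words can be exchanged successively for these letters in the basis, so $B$ and $B'$ are independent.

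Consider one of the $2r$ words, and condition on everything except its $z_1,\dots,z_L$. The rest of the word and the earlier words involve at most $2r\ell$ letters. If no $z_i$ serves our purpose, then at least $L/2$ of the $z_i$ are among those letters or repeat an earlier $z_j$. This has probability at most $2^L(5(2r\ell+L)/n)^{L/2}$. Since $r\ell=o(n)$, the probability $\eta$ that $B,B'$ are not independent is at most $4^{-L}/25$.

{\it Conclusion.} Suppose that $B$ is active with probability $p>0$, and take $N=\lceil4d/p\rceil$ independent samples. By Chebyshev's inequality, at least $d$ of them are active with probability at least $1/2$. They are pairwise independent with probability at least $1-N^2\eta/2$. Lemma \ref{active} forces $N^2\eta\ge1$, so $p\le5d\sqrt\eta\le d\,2^{-L}$. Summing over all moments and all sets of positions gives at most $(n^2+1)n^rd\,2^{-L}\le n^{-3}$.
\end{proof}

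\subsection{Contraction of equivariant maps}

Let $\mathcal S=\GL(d,\C)/{\rm U}(d)$ be the symmetric space. For a $\Gamma$-invariant set $\mathcal G\subseteq\mathcal B$, the $\Gamma$-equivariant maps $\mathcal G\to\mathcal S$ form a finite product of copies of $\mathcal S$. This is a Hadamard manifold, with metric
$$\dist_{\mathcal G}(f,f')^2=\sum_{\omega\in\Gamma\backslash\mathcal G}\dist(f(\omega),f'(\omega))^2 .$$
Put $(sf)(\omega)=f(\omega s)$. For an equivariant map $f$ on $\mathcal B$, let $D(f)$ be the maximum of $\dist_{\mathcal B}(f,sf)$ over the Nielsen moves $s$. Define $D_{\rm good}(f)$ in the same way, summing only over good $\omega$. The exponents $O(1)$ below are absolute.

\begin{lemma}\label{contract}
For every $f$ there is $f'$ with $D_{\rm good}(f')\le n^{O(1)}2^{-m/3}D(f)$.
\end{lemma}
\begin{proof}
For a set $J$ of at most $r$ positions, let $\mathcal G(J)$ be the set of bases whose entries in $J$ generate an inactive factor. The group $\SA_J$ acts through a finite group on the maps defined on $\mathcal G(J)$. Let $\pi_J$ be the operation which projects $f|_{\mathcal G(J)}$ to the nearest $\SA_J$-invariant map and leaves $f$ unchanged elsewhere. It acts separately on each $\SA_J$-orbit in $\Gamma\backslash\mathcal B$. So it is $1$-Lipschitz for $\dist_{\mathcal G}$ whenever $\mathcal G$ is $\SA_J$-invariant. It commutes with the moves on positions outside $J$.

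Divide the positions into consecutive intervals $J_1,\dots,J_t$, of lengths between $2m$ and $4m$. Let $I_j$ consist of the last $m$ positions of $J_j$ and the first $m$ of $J_{j+1}$. Put
$$f'=\pi_{J_t}\cdots\pi_{J_1}\;\pi_{I_{t-1}}\cdots\pi_{I_1}f .$$
Within each of the two groups of operations the sets are disjoint. So no operation increases the displacement under the moves belonging to another set of its group. Corollary \ref{hadamard}(i) therefore shows that all intermediate maps $f_1$ satisfy $D(f_1)\le n^{O(1)}D(f)$.

Fix $j$, put $J=J_j\cup J_{j+1}$, and restrict the maps to $\mathcal G(J)$. This set is invariant under $\SA_J$ and under all $\SA_{J_i}$, and it lies in $\mathcal G(I_j)$. Just before $\pi_{J_j}$ is applied, the map is $\SA_{I_j}$-invariant there. Its distance $\Delta$ from the $\SA_J$-invariant maps is at most $n^{O(1)}D(f)$. By Corollary \ref{hadamard}(ii), $\pi_{J_j}$ brings it within $2^{1-m/3}\Delta$ of its projection to the $\SA_{J_j\cup I_j}$-invariant maps. That projection is still within $\Delta$ of the $\SA_J$-invariant maps. By Corollary \ref{hadamard}(ii) again, after $\pi_{J_{j+1}}$ the map is within $2^{2-m/3}\Delta$ of an $\SA_J$-invariant one. The later operations preserve this. Hence
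\begin{equation}\label{window}
\dist_{\mathcal G(J)}(f',af')\le n^{O(1)}2^{-m/3}D(f)\qquad(a\in\SA_J).
\end{equation}

Any Nielsen move $s$ is a product of at most $2n$ elements of the groups $\SA_{J_j\cup J_{j+1}}$: bring the two entries together by signed transpositions, multiply, and undo the transpositions. Starting from $\omega$, each basis passed through is a signed permutation of $\omega$ or of $\omega s$. If $\omega$ is good, these bases lie in all the sets $\mathcal G(J_j\cup J_{j+1})$, because $r=8m+1$. So the lemma follows from (\ref{window}).
\end{proof}

\begin{lemma}\label{repair}
For every $f'$ there is $f''$ with $D(f'')\le8n^2D_{\rm good}(f')$.
\end{lemma}
\begin{proof}
Call a value of $g$ {\it typical for} $\omega$ if, for every $s$ as in Proposition \ref{paths}, the path from $\omega g$ to $\omega sg'$ consists of good bases with conditional probability at least $3/4$. There are at most $4n^2$ choices of $s$. By Markov's inequality, $g$ is typical with probability at least $1/2$. Let $f''(\omega)$ be the barycentre of $f'(\omega g)$, with $g$ conditioned to be typical. This map is equivariant.

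Fix a Nielsen move $s$, and take independent copies $g,g_1,g'$. Consider the path from $\omega g$ to $\omega sg'$ and the path from $\omega sg_1$ to $\omega sg'$. Let $\Lambda(\omega)$ and $\Lambda_1(\omega)$ be the sums of the $f'$-lengths of those of their edges which start at a good basis. If $g$ is typical for $\omega$ and $g_1$ is typical for $\omega s$, then both paths are good with conditional probability at least $1/2$. In that case
$$\dist(f'(\omega g),f'(\omega sg_1))\le2\,\mathbb E(\Lambda(\omega)\mid g)+2\,\mathbb E(\Lambda_1(\omega)\mid g_1).$$
The distance between two barycentres is at most the average distance between the points \cite{St}. So
$$\dist(f''(\omega),f''(\omega s))\le4\,\mathbb E(\Lambda(\omega)+\Lambda_1(\omega)).$$
The random words which define the paths do not depend on $\omega$, and right multiplication permutes $\Gamma\backslash\mathcal B$. Taking $\ell^2$-norms in $\omega$ gives the assertion.
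\end{proof}

\begin{proof}[Proof of Theorem \ref{fixed}]
By the choice of $m$, the two lemmas give $D(f'')\le D(f)/2$. So $\inf_fD(f)=0$. Fix $\omega$ and $\varphi\in\Gamma$. Then $\varphi^2\omega$ is obtained from $\omega$ by some number $k$ of Nielsen moves, and $\rho(\varphi^2)$ moves $f(\omega)$ by at most $kD(f)$. Thus $\rho(\varphi^2)$ has translation length zero on $\mathcal S$, which means that its eigenvalues have absolute value one.
\end{proof}

\begin{corollary}\label{finite}
Let $n\ge n_0$ and let $\rho$ be integral. If $d\le2^{n^{1/5}}$ and $\rho$ kills transvections, then $\rho(\Gamma)$ is finite. In particular $\rho(\Gamma)$ is finite if $d<n/6$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{fixed} to all Galois conjugates of $\rho$. By Kronecker's theorem all eigenvalues are roots of unity, so $\rho(\Gamma)$ is virtually unipotent. By property (T) it is finite. For the last statement use Corollary \ref{lower}.
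\end{proof}

\section{Representations of at most quadratic dimension}\label{Quad}

In this section we recover a representation of $F$ from the transvections. We assume that $\rho$ is integral and irreducible, that its image has connected, non-trivial Zariski closure, and that $d\le n^2/1000$. By Corollary \ref{finite}, $\rho$ does not kill transvections. A free factor, or a set of letters, is {\it small} if its rank, or size, is at most $n/5$.

\subsection{Products of transvections}

Products below are taken in the associative algebra $\End(E)$.

\begin{lemma}\label{disjoint}
If $I,I'$ are disjoint sets of at most $n/2$ letters, then $\h(I)\h(I')=0$.
\end{lemma}
\begin{proof}
We may assume that both sets have $\lfloor n/2\rfloor$ letters. The algebras $\h=\h(I)$ and $\h'=\h(I')$ commute, so the composition factors of $E$ under them are tensor products $E_1\otimes E_2$. By Corollary \ref{finite} for $F_I$ and $F_{I'}$, a non-trivial $E_i$ has dimension at least $n/13$. So one of the two is always trivial, and $\mathfrak s\mathfrak s'=0$ for Levi subalgebras $\mathfrak s\le\h$, $\mathfrak s'\le\h'$. A perfect Lie algebra is generated as an ideal by a Levi subalgebra. Hence $\h$ kills the $\h$-module $\mathfrak s'E$. Then $\mathfrak s'$, and with it $\h'$, kills the $\h'$-module $\h E$.
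\end{proof}

We shall use this constantly, together with the inclusion $\n_b(F_I)\le\h(I\cup\{b\})$.

\begin{lemma}\label{square}
Let $I$ be small, and let $b,x_1,x_2$ be distinct letters outside $I$. Take $u_1,u_2,q$ as in Lemma \ref{fox} for $C=\langle x_1,x_2\rangle$. Then $\n_b(F_I)^2=0$, and for $\gamma\in F_I\cap R$ we have
\begin{equation}\label{exact}
qN_b(\gamma)=\sum_{i=1}^2\bigl(N_{x_i}(\gamma)N_b(u_i)-N_b(u_i)N_{x_i}(\gamma)\bigr).
\end{equation}
\end{lemma}
\begin{proof}
{\it Step 1.} Let $I,I'$ be disjoint small sets of at least two letters, not containing $b$. We show that $\n_b(F_I)$ and $\n_b(F_{I'})$ commute. Add two new letters to each set, and call the resulting factors $P,P'$. Let $\kk$ be the nilpotent Lie algebra generated by the $\n_b(B)$, for all free factors $B$ of corank at least two in $P$. It contains $\n_b(F_I)$ and is normalised by $\h(P)$. Apply Lemma \ref{stein} to $B$ and a factor of rank two in a complement of $B$ in $P$. Expanding the left side of (\ref{st}) in powers of $\operatorname{ad}N_b(u)$ gives
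$$\kk=[\h(P),\kk]+[\kk,\kk].$$
Hence $\kk$ is generated by elements $N_b(\eta)$ with $\eta=\varphi(\xi)-\xi$. Here $\xi\in\mathfrak l(P)$, and $\varphi\in\Gamma\cap\Aut(P)$ is mapped into the connected group with Lie algebra $\h(P)$. Define $\kk'$ and $\eta'$ in the same way for $P'$.

Let $\cA$ and $\cA'$ be the associative algebras without unit generated by $\h(P)$ and $\h(P')$. Then $\rho(\varphi)^{\pm1}-1\in\cA$. For a letter $z$ outside $P*P'$ we have $N_z(\eta)=\rho(\varphi)N_z(\xi)\rho(\varphi)^{-1}-N_z(\xi)$. By Lemma \ref{disjoint}, $\cA$ annihilates $\n_z(P')$ on both sides, and $\cA'$ annihilates $\n_z(P)$. It follows that
\begin{equation}\label{ends}
N_z(\eta)N_z(\eta')\in\cA\End(E)\cA',\qquad N_z(\eta')N_z(\eta)\in\cA'\End(E)\cA .
\end{equation}
Put $\delta=[\eta,\eta']\in\mathfrak l(P*P')$, and take two further letters $z_1,z_2$. By (\ref{ends}) and Lemma \ref{disjoint}, $\n_b(\langle z_1,z_2\rangle)$ annihilates each $N_{z_i}(\delta)$ on both sides. Lemma \ref{stein} gives $N_b(\delta)=0$. So $\kk$ and $\kk'$ commute. Using this and (\ref{ends}) for $z=b$, we also get
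\begin{equation}\label{left}
\n_b(F_I)\,\n_b(F_{I'})\subseteq\cA'\End(E).
\end{equation}

{\it Step 2.} For $g\in C$, apply Step 1 to $gF_Ig^{-1}$ and $C$, in the basis where the letters of $I$ are conjugated by $g$. We find that $\n_b(C)$ commutes with all $N_b(g\gamma g^{-1})$. So the left side of (\ref{st}) reduces to $[N_{x_i}(\gamma),N_b(u)]$, and the right side depends only on the image of $\partial_iu$ in $\Z[C/C_0]$. This proves (\ref{exact}).

{\it Step 3.} With $I,I'$ as in Step 1, let $\gamma'\in F_{I'}\cap R$, and use (\ref{exact}) with $C$ chosen away from $P'$. We have $N_{x_i}(\gamma)N_b(\gamma')=0$ and $N_{x_i}(\gamma)\cA'=0$. By (\ref{left}) for $C$ and $F_{I'}$, the product $N_b(u_i)N_b(\gamma')$ lies in $\cA'\End(E)$. Hence $N_b(\gamma)N_b(\gamma')=0$.

In particular $N_b(\gamma_1)N_b(u_i)=0$ for $\gamma_1\in F_I\cap R$. Also $N_b(\gamma_1)$ commutes with $N_{x_i}(\gamma)$. Multiplying (\ref{exact}) on the left by $N_b(\gamma_1)$ therefore gives zero.
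\end{proof}

Thus $N_\sigma:P_0\to\End(E)$ is an additive homomorphism whenever $P$ is small. Following (\ref{exact}), we write $N_b(\gamma)=M_b(\gamma)+M_b^+(\gamma)$, where
\begin{equation}\label{defM}
M_b(\gamma)=-\frac1q\sum_iN_b(u_i)N_{x_i}(\gamma),\qquad M_b^+(\gamma)=\frac1q\sum_iN_{x_i}(\gamma)N_b(u_i).
\end{equation}
Passing to $E^*$ exchanges the two terms, up to sign and transposition. So, after dualising if necessary, we assume from now on that $M_b(\gamma)\ne0$ for some $\gamma$ in a free factor of rank two.

\begin{lemma}\label{M}
Let $P$ be small, $\gamma\in P_0$ and $\sigma=(b,A)\in\Sigma(P)$. The operator $M_\sigma(\gamma)=M_b(\gamma)$ depends only on $\sigma$ and $\gamma$. With the notation of {\rm(\ref{defM})},
\begin{equation}\label{M12}
M_b(\gamma)=-\frac1q\sum_iN_b(u_i)M_{x_i}(\gamma)=-\frac1q\sum_iM_b(u_i)N_{x_i}(\gamma).
\end{equation}
Moreover $M_{(b,A)}(w\gamma w^{-1})=M_{(bw,A)}(\gamma)$ for $w\in P$.
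\end{lemma}
\begin{proof}
In the same basis take another pair $C'=\langle x'_1,x'_2\rangle$, disjoint from $C$, with data $u'_j,q'$. Mark the operators defined from it by a prime. Lemma \ref{disjoint} gives
\begin{equation}\label{plus}
N_b(u_i)\,M'^{+}_{x_i}(\gamma)=0,\qquad M'^{+}_b(u_i)\,N_{x_i}(\gamma)=0,
\end{equation}
and the same holds with $C$ and $C'$ exchanged. Hence
$$M_b(\gamma)=\frac1{qq'}\sum_{i,j}N_b(u_i)N_{x_i}(u'_j)N_{x'_j}(\gamma)=-\frac1{q'}\sum_jM_b(u'_j)N_{x'_j}(\gamma)=M'_b(\gamma).$$
So, for a given basis of a complement of $P$ in $A$, the choices do not matter. A move as in {\bf G} on that basis involves at most two letters. Choosing $C$ away from them, we see that it does not change $M_b(\gamma)$. Nor does $P$ matter, since we may replace it by the smallest free factor containing $\gamma$. Now (\ref{M12}) follows from (\ref{plus}).

For the last formula, compute the left side with the letters $wx_iw^{-1}$ and the elements $wu_iw^{-1}$, and the right side with $x_i$ and $u_i$. The transvections which occur are the same.
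\end{proof}

\subsection{The coefficient module}

Let $P$ be small, of rank at least two. For $\gamma\in P_0$ and $e\in E$ consider the function
$$[\gamma,e]:\Sigma(P)\to E,\qquad\sigma\mapsto M_\sigma(\gamma)e .$$
It is additive in $\gamma$ and linear in $e$. Let $\cV(P)$ be the span of these functions.

\begin{lemma}\label{local}
{\rm (i)} A function in $\cV(P)$ is determined by its values at the cuts given by any two letters of a basis of a complement of $P$.

{\rm (ii)} If $P\le P'$ have ranks between $2$ and $n/5-2$, the restriction map $\cV(P)\to\cV(P')$ is an isomorphism.
\end{lemma}
\begin{proof}
(i) If the function vanishes at two letters, then by the first equality in (\ref{M12}) it vanishes at all letters of that basis. A move as in {\bf G} changes at most two of the corresponding cuts. So the function vanishes at all letters of every such basis, hence on $\Sigma(P)$.

(ii) The restriction maps are injective by (i). Choose a factor $C$ of rank two independent of $P'$, and regard all spaces as subspaces of $\cV(P'*C)$. By (i) and the last expression in (\ref{M12}), we have $[\gamma,e]=-q^{-1}\sum_i[u_i,N_{x_i}(\gamma)e]$ for $\gamma\in P'_0$. So $\cV(P')\subseteq\cV(C)$. For the same reason $\cV(C)\subseteq\cV(B)$ for a factor $B\le P$ of rank two.
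\end{proof}

Put $k=\lfloor n/6\rfloor$, and let $\cP$ be the poset of free factors of rank between $2$ and $k$. We define
$$V=\operatorname*{colim}_{P\in\cP}\cV(P).$$

\begin{proposition}\label{V}
Each map $\cV(P)\to V$ is an isomorphism, and $0<\dim V\le n/100$. The formulas
$$w[\gamma,e]=[w\gamma w^{-1},e],\qquad\varphi[\gamma,e]=[\varphi(\gamma),\rho(\varphi)e]\qquad(w\in F,\ \varphi\in\Gamma)$$
make $V$ a module for $F\rtimes\Gamma$, on which $P_0$ acts trivially for every $P\in\cP$.
\end{proposition}
\begin{proof}
For a basis $\omega$, let $\cP(\omega)\subseteq\cP$ consist of the factors generated by entries of $\omega$. This truncated Boolean lattice is simply connected. So the spaces $\cV(P)$, $P\in\cP(\omega)$, are canonically identified with a single space $V(\omega)$. Let $\omega'$ come from $\omega$ by a Nielsen move, an inversion or a transposition. Then $\cP(\omega)\cap\cP(\omega')$ is connected, and any of its elements gives the same isomorphism $V(\omega)\to V(\omega')$. On these generators, $\Aut(F)$ has a presentation in which every relator involves at most five letters (see \cite{Ge}). Along a relator we can use one factor $P$ throughout. Thus all $V(\omega)$ are identified consistently. By {\bf G}, the bases with $P\in\cP(\omega)$ are joined by moves through such bases, so the resulting identification with $\cV(P)$ is well defined. Each inclusion in $\cP$ lies in some $\cP(\omega)$. This proves the first assertion. By our assumption on $M$, we have $V\ne0$.

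Take $P$ of rank two, and choose $t=\lfloor(n-2)/4\rfloor$ disjoint blocks $\{x_j,y_j,b_j,b'_j\}$ in a basis of a complement. Consider
$$\cV(P)^t\to E^2,\qquad(v_1,\dots,v_t)\mapsto\sum_j(v_j(x_j),v_j(y_j)).$$
For $u\in\langle x_j,y_j\rangle\cap R$, the operators $N_{b_j}(u)$ and $N_{b'_j}(u)$ kill the values at the letters of the other blocks, by (\ref{defM}) and Lemma \ref{disjoint}. So (\ref{M12}) recovers $v_j(b_j)$ and $v_j(b'_j)$ from the sum. By Lemma \ref{local}(i) the map is injective, and $\dim V\le2d/t\le n/100$.

The action of $\Gamma$ is well defined because $\rho(\varphi)M_\sigma(\gamma)\rho(\varphi)^{-1}=M_{\varphi\sigma}(\varphi(\gamma))$. We must also see that the formula for $w$ defines a map $\cV(P)\to\cV(wPw^{-1})$. Suppose first that $w$ is a letter of a basis containing a basis of $P$. Then this follows from the last formula of Lemma \ref{M}, applied to the factor $\langle P,w\rangle$, and from Lemma \ref{local}(ii). A general conjugation is a composite of such conjugations, taken in successive conjugates of the basis. These maps respect inclusions, so they act on $V$. Finally $P_0$ acts trivially on $\cV(P)$, as $[\gamma,e]$ is additive in $\gamma\in P_0$.
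\end{proof}

We now replace $V$ by an irreducible quotient of this $F\rtimes\Gamma$-module, and put $h=\dim V$. By Clifford's theorem, $V$ is semisimple as an $F$-module.

\begin{lemma}\label{Vfinite}
The image of $F$ in $\GL(V)$ is finite.
\end{lemma}
\begin{proof}
By semisimplicity it is enough to show that all eigenvalues are roots of unity. By \cite[Lemma 4.1]{Ti}, it then suffices to show that the image is bounded whenever its field of definition is embedded in a local field $\mathbb K$. Any $k$ letters generate a finite group, and $k>2h+1$.

Let $\mathbb K$ be non-archimedean. The building of $\operatorname{PGL}(h,\mathbb K)$ has dimension $h-1$, and the convex fixed sets of any $h$ letters meet. By Helly's theorem for CAT(0) complexes \cite{Fa}, all of them meet. As the determinants are roots of unity, the image is bounded.

Let $\mathbb K=\C$. A chain of unital semisimple subalgebras of $M(h,\C)$ has fewer than $2h$ members, since the number $\sum(2m_i-1)$ attached to $\prod M(m_i,\C)$ increases strictly along it. So there is a set $I$ of fewer than $2h$ letters whose commutant does not shrink when any letter $x$ is added. The finite images of $F_I$ and of $\langle F_I,x\rangle$ then have the same invariant Hermitian forms. Hence a positive definite form which is invariant under $F_I$ is invariant under $F$.
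\end{proof}

\subsection{The cohomology class}

\begin{proposition}\label{embed}
There is an injective $\Gamma$-equivariant linear map $E\to H^1(F,V)$.
\end{proposition}
\begin{proof}
Fix $e\in E$. For $P\in\cP$, the map $\gamma\mapsto[\gamma,e]$ is a $P$-equivariant homomorphism $P_0\to V$. Since $P/P_0$ is finite, it is the restriction of a unique class $c_P\in H^1(P,V)$. These classes are compatible with inclusions, and we glue them together.

Given a basis, choose a set $I$ of letters with $2\le|I|\le h+2$ and $V^{F_I}=V^F$. Fix a cocycle on $F_I$ representing $c_{F_I}$. For every $J\supseteq I$ with $|J|\le k$, it has exactly one extension to a cocycle representing $c_{F_J}$. Indeed, a coboundary which vanishes on $F_I$ is zero. The extensions are therefore compatible. They define a class in $H^1(F,V)$ which restricts to $c_{F_J}$ for all $J$ with $2\le|J|\le k-h-2$. By the same reasoning, a class in $H^1(F,V)$ is determined by its restrictions to the $F_J$ with $2\le|J|\le h+3$.

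After a Nielsen move, any $h+3$ new letters lie in the factor generated by $h+4$ old ones, and $h+4\le k-h-2$. So our class does not depend on the basis. It is the unique class which restricts to $c_P$ for all $P\in\cP$ of rank at most $k-h-2$. Hence it depends linearly and equivariantly on $e$. The resulting map is non-zero, since the $[\gamma,e]$ with $\gamma$ in one factor of rank two span $V$. It is injective because $E$ is irreducible.
\end{proof}

\section{Completion of proofs}\label{Proofs}

It remains to remove the action of $\Gamma$ on $V$, and to see that the pieces $H^1(F,V)$ which arise are irreducible. The second point is covered by \cite{GL} for redundant presentations, but we do not know that ours are redundant.

\begin{lemma}\label{dense}
Let $V_0$ be an irreducible representation of $F$ with finite image, of dimension $h\le n/100$, and put $W=H^1(F,V_0)$. The Lie algebra $\mathfrak g$ of the Zariski closure of the corresponding group $\Gamma(G,\pi)$ in $\GL(W)$ contains $\mathfrak{sl}(W)$.
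\end{lemma}
\begin{proof}
This is clear if $V_0$ is trivial. Otherwise, as in Lemma \ref{Vfinite}, there is a set $I$ of at most $2h$ letters on which $V_0$ is irreducible and non-trivial. For a letter $z$, let $U_z\le W$ consist of the classes of cocycles which vanish on all other letters. These subspaces span $W$.

Let $z\notin I$, with cut $(z,A)$. Then $U_z\cong V_0$ and $W/U_z=H^1(A,V_0)$. For $\gamma\in A\cap\ker\pi$, the transvection $\tau_z(\gamma)$ changes the value of a cocycle $c$ at $z$ by $-z\,c(\gamma)$. Since $V_0$ is irreducible under $A$, Schur's lemma shows that the maps $c\mapsto c(\gamma)$ span $\Hom(H^1(A,V_0),V_0)$. So $\mathfrak g\supseteq\Hom(W/U_z,U_z)$.

If two non-zero subspaces $U,U'$ meet trivially, then $\Hom(W/U,U)$ and $\Hom(W/U',U')$ generate the Lie algebra of all traceless maps $W\to U\oplus U'$. It follows that the vectors $v$ with $\Hom(W/\C v,\C v)\subseteq\mathfrak g$ form a subspace $W'$, and that $W'$ contains $U_{x_1}\oplus U_{x_2}$ for two letters $x_1,x_2\notin I$. This subspace is invariant under $\Gamma(G,\pi)$. Applying $\tau_b(u_1)$ and $\tau_b(u_2)$, with $u_i$ as in Lemma \ref{fox} for the subgroup $\langle x_1,x_2\rangle\cap\ker\pi$, we see that it contains every $U_b$. So $W'=W$.
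\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Shrink $\Gamma$ so that the Zariski closure of its image is connected, and let $E$ be a non-trivial composition factor. It stays irreducible on all subgroups of finite index. After replacing $E$ by $E^*$ if necessary, Section \ref{Quad} provides $V$ and an embedding $E\to H^1(F,V)$.

By Lemma \ref{Vfinite}, some characteristic subgroup $K\le F$ of finite index acts trivially on $V$. Restriction embeds $H^1(F,V)$ in $H^1(K,\C)\otimes V$, with the diagonal action of $\Gamma$. So we have a non-zero equivariant map
$$V^*\to\Hom(E,H^1(K,\C)).$$
Its image is an integral representation of $\Gamma$, being contained in one, and has dimension at most $n/100$. By Corollary \ref{finite}, a subgroup $\Gamma_0$ of finite index acts trivially on it. We may assume that $\Gamma_0$ acts trivially on $F/K$. We obtain a non-zero $\Gamma_0$-map from $E$ to the sum of those terms of (\ref{decomp}) which belong to constituents $V_0$ of $V$. So $E$ embeds in some $H^1(F,V_0)$ with $\dim V_0\le n/100$. By Lemma \ref{dense} the embedding is onto.
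\end{proof}

\begin{proof}[Proof of Corollary \ref{types} and Theorem \ref{slm}]
Take a non-trivial composition factor of $\C^d$ under $\mathcal H$. By Zariski density it is irreducible under every subgroup of finite index. By the preceding proof, it is virtually $H^1(F,V_0)$ or its dual, with $\dim V_0\le n/100$. Lemma \ref{dense} shows that the Lie algebra of $\mathcal H$ is $\mathfrak{sl}(m,\C)$, with $m=n$ or $m=(n-1)\dim V_0$. This gives the corollary and one direction of the theorem. The other direction comes from the action on $F/F'$ and from \cite[Corollary 1.2]{GL}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transv} and Corollary \ref{cocompact}]
The theorem follows from Corollary \ref{finite} and Lemma \ref{unip}. The corollary follows from the theorem, because a cocompact arithmetic subgroup $\mathcal H(\Z)$ of a semisimple group has no non-trivial unipotent element (Godement's criterion, see \cite{PlR}).
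\end{proof}

\section{Concluding remarks and open problems}\label{Concl}

\subsection{Larger dimensions}

Our results do not classify all integral representations. We expect the following for large $n$.

\medskip
{\it Conjecture: If $\rho$ is an integral representation of a finite index subgroup of $\Aut(F_n)$, then every simple factor of the Zariski closure of its image comes from some $H^1(F,V)$, where $V$ has finite image.}
\medskip

The quadratic bound entered at two places. It excluded tensor products in Lemma \ref{disjoint}. It also made $V$ small compared with $n$, which we used from Lemma \ref{Vfinite} onwards. Up to dimension $2^{n^{1/5}}$, Theorem \ref{transv} reduces the conjecture to a question about the relations among the unipotent groups $\rho(\tau_\sigma(B_0))$. Beyond that dimension we do not know whether a representation which kills transvections can have infinite image.

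\subsection{Integrality and small ranks}

Integrality was used only through Corollary \ref{finite}. An analogue of Theorem \ref{fixed} for non-archimedean absolute values would extend Theorems \ref{main} and \ref{transv} to all complex representations. Our proof does not give it, since Corollary \ref{hadamard} depends on the tangent spaces being Euclidean.

The constant $n_0$ is effective, but we have not tried to estimate it. Some bound is needed for the conjecture above, since $\Aut(F_3)$ virtually maps onto a non-abelian free group \cite{GL}.

\end{document}
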